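\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stabilization of Rayleigh--Taylor instability by vibration]{Nonlinear stabilization of the viscous Rayleigh--Taylor instability by vertical vibration}
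\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a heavy viscous fluid lying on a lighter one in a two- or three-dimensional periodic slab with Navier-slip walls. The slab is shaken vertically with frequency $\omega$ and peak speed $V$. Experiments going back to Wolf (1969) show that such a vibration can hold the heavy fluid in place. We prove this for the full two-phase Navier--Stokes equations, with arbitrary viscosities and arbitrarily weak surface tension. There is an explicit speed $V_c$ such that, for all large $\omega$, the inverted state is nonlinearly exponentially stable if $V>V_c$ and nonlinearly unstable if $V<V_c$. The decay rate does not depend on $\omega$, and the size of the admissible perturbations decreases at most like $1/\log\omega$, although the oscillating part of gravity has size $V\omega$. The sharp interface and its tension are both needed. For every $V$ and $\omega$, a smooth increasing density profile keeps infinitely many unstable Floquet modes at each large wave number, and an interface without tension keeps at least one.
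\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A heavy fluid placed on top of a lighter one falls. This is the Rayleigh--Taylor (RT) instability \cite{Ray,Tay}. It is a main obstacle in inertial confinement fusion, and much of the literature is about ways of stopping it. Viscosity does not stop it: see \cite{JJN,LN} for smooth density profiles, \cite{PS,WT} for sharp interfaces and \cite{JL} for a diffuse interface model. Nor does slip at the walls. In a slab with Navier-slip conditions, Nguy\~{\^e}n \cite{Ng} showed that above a threshold of viscosity each wave number carries infinitely many unstable normal modes. Static remedies, such as a magnetic field \cite{JJ} or surface tension \cite{WTK}, work when they exceed a critical strength. For surface tension this means a container no wider than a few capillary lengths.

A remedy of another kind is suggested by the inverted pendulum, which stands upright when its pivot vibrates \cite{Kap}. Wolf \cite{Wo1,Wo2} held a viscous liquid above air by shaking the container, and Apffel, Novkoski, Eddi and Fort \cite{ANEF} levitated large liquid layers in this way. Troyon and Gruber \cite{TG} analyzed the linearized problem and explained why both viscosity and surface tension are needed. Formal averaged and weakly nonlinear theories are developed in \cite{LC,LMV}.

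We know of no proof of this effect for the nonlinear equations. The closest rigorous result is that of Altizio, Tice, Wu and Yasuda \cite{ATWY}. It concerns a layer that is already stable and shows that a weak vibration does not destabilize it. Averaging has been justified for vibrational convection with thermal diffusion in a fixed domain \cite{Sim}, where there is no free boundary.

In this paper we settle the question at high frequency. Let $d\in\{2,3\}$, $\T=(\R/2\pi L\Z)^{d-1}$, $I=(-h_-,h_+)$ and $\Omega=\T\times I$, with points $(x,y)$ and vertical unit vector $e$. We write vectors as $U=(U_h,U_d)$. In the frame of the container, gravity is
\[
g(t)=g+V\omega\cos\omega t,\qquad g>0 .
\]
The two fluids have densities $\rho_+>\rho_->0$ and viscosities $\mu_\pm>0$. They occupy $\Omega_\pm(t)=\{\pm(y-\eta(t,x))>0\}$, where $\eta$ has mean zero, and there
\begin{equation}\label{NS}
\rho_\pm(\partial_tU+U\cdot\nabla U)+\nabla P=\mu_\pm\Delta U-\rho_\pm g(t)e,\qquad \dv U=0 .
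\end{equation}
On the interface $\{y=\eta\}$, with upward unit normal $\mathbf n$,
\begin{equation}\label{Int}
\jump U=0,\qquad \jump{P-2\mu\DD U}\mathbf n=\kappa\cH(\eta)\mathbf n,\qquad \partial_t\eta=U\cdot(-\nabla\eta,1).
\end{equation}
Here $\jump f=f_+-f_-$, $\DD U$ is the symmetric gradient, $\kappa$ is the surface tension and $\cH(\eta)=\dv(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$. On the walls we impose the Navier conditions, with the sign convention of \cite{Ng},
\begin{equation}\label{Wall}
U_d=0,\qquad \mu_\pm\partial_yU_h=\pm\xi_\pm U_h\qquad\text{at }y=\pm h_\pm .
\end{equation}
The inverted state $U=0$, $\eta=0$, $P=-\rho_\pm g(t)y$ is a solution.

Our first goal is to find out when vibration must fail. Theorem \ref{ThmNo} shows that the infinite family of unstable modes of \cite{Ng} survives every vibration at large wave numbers. So the smooth profiles of that paper cannot be stabilized in this way. The same holds for an interface with $\kappa=0$.

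Our second and main goal is to show that every $\kappa>0$ is enough, and to find the exact threshold. This is the content of Theorems \ref{ThmStab} and \ref{ThmInst}. There are three difficulties. The forcing has size $V\omega\gg1$, while the restoring force is a second order effect of size $V^2$. Parametric resonance has to be excluded at all wave numbers at once. Finally, the oscillating part of the velocity tends to a vortex sheet as $\omega\to\infty$, so estimates of Sobolev type are not uniform. We work instead in a space--time Wiener algebra with values in $L^\infty(I)$. In it a vertical derivative is measured against the inverse thickness of the Stokes layer at each temporal frequency. The linear estimate then reduces to a scalar recursion, and the nonlinear estimate to inequalities between weights.

Several ingredients are borrowed. The value of the threshold is the one predicted by formal averaging \cite{Wo1,TG,LMV}. The flattening of the interface is Beale's \cite{Bea}. The Floquet recursion for viscous fluids goes back to Kumar and Tuckerman \cite{KT}. Wiener norms for interface problems appear in \cite{DR}, and the exponential weights in the appendix follow \cite{CT}. The last step in the proof of Theorem \ref{ThmNo} is the operator method of \cite{LN,Ng}.

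Section \ref{SecMain} contains the formulation and the statements. Section \ref{SecPre} collects estimates for the Stokes problem and introduces the function spaces. The linear analysis is in Section \ref{SecLin} and the nonlinear analysis in Section \ref{SecNon}. An appendix proves the resolvent estimate.

\section{Main results}\label{SecMain}

\subsection{The governing equations}

Wave numbers $k$ range over $L^{-1}\Z^{d-1}$, and $\br k=(1+|k|^2)^{1/2}$. Fix $\chi\in C_c^\infty(I)$ with $\chi(0)=1$ and set
\[
\bar\eta=\sum_k\hat\eta(k)\chi(\br ky)e^{ik\cdot x},\qquad \Phi=(x,y+\bar\eta),\qquad p=\nabla\bar\eta .
\]
For small $\eta$, the map $\Phi$ is a diffeomorphism of $\Omega$. It is the identity near the walls and sends $\{y=0\}$ to the interface. Let $J=1+p_d$ and $N=J^{-1}D\Phi$. Both are analytic functions of $p$, and $N=\mathrm{Id}$ when $p=0$. Define $u$ by $U\circ\Phi=Nu$. Then $u$ belongs to
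\[
\cV=\{\varphi\in H^1(\Omega):\ \dv\varphi=0,\ \varphi_d=0\text{ on the walls}\},
\]
and the kinematic condition becomes the linear equation
\begin{equation}\label{Kin}
\partial_t\eta=bu,\qquad bu:=u_d(\cdot,0).
\end{equation}
From now on $\rho$ and $\mu$ equal $\rho_\pm$ and $\mu_\pm$ for $\pm y>0$, and $\DD_pv$ is the symmetric part of $Dv\,(D\Phi)^{-1}$. In the new variables the material derivative is $\partial_t+J^{-1}(u-e\,\partial_t\bar\eta)\cdot\nabla$. The field $u-e\,\partial_t\bar\eta$ has divergence $-\partial_tJ$ and is tangent to $\{y=0\}$ and to the walls. We test \eqref{NS} with $(N\varphi)\circ\Phi^{-1}$, where $\varphi\in\cV$, and obtain
\begin{equation}\label{Weak}
\begin{split}
&\frac d{dt}\int_\Omega\rho J\,Nu\cdot N\varphi
-\int_\Omega\rho\,Nu\cdot\Big(J(\partial_tN)\varphi+\big((u-e\,\partial_t\bar\eta)\cdot\nabla\big)(N\varphi)\Big)\\
&\quad+\int_\Omega2\mu J\,\DD_p(Nu):\DD_p(N\varphi)-\sum_\pm\xi_\pm\int_{y=\pm h_\pm}u\cdot\varphi\\
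&\qquad=\int_\T\big(\kappa\cH(\eta)+\jump\rho\,g(t)\eta\big)\,b\varphi .
\end{split}
\end{equation}
By a \emph{solution} we mean a pair $z=(u,\eta)$, continuous in time with values in $(\cV\cap W^{1,\infty})\times C^3(\T)$, that satisfies \eqref{Kin} and \eqref{Weak}. Put
\[
\fm(u,\varphi)=\int_\Omega\rho\,u\cdot\varphi,\qquad
\fa(u,\varphi)=\int_\Omega2\mu\,\DD u:\DD\varphi-\sum_\pm\xi_\pm\int_{y=\pm h_\pm}u\cdot\varphi .
\]
We write \eqref{Weak} as $\cL z=\cN(z)$, where $\cN$ is at least quadratic and
\[
\br{\cL z,\varphi}=\fm(\partial_tu,\varphi)+\fa(u,\varphi)-\int_\T\big(\kappa\Delta\eta+\jump\rho\,g(t)\eta\big)b\varphi .
\]
The gravity term in \eqref{Weak} is exactly linear. Hence \emph{$\cN$ does not depend on $\omega$}.

We shall also consider the model of \cite{Ng}: one fluid of viscosity $\mu$ with a profile $\rho_0\in C^1(\bar I)$, where $\rho_0>0$ and $\rho_0'>0$ on $\bar I$. Under vibration its linearization is
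\begin{equation}\label{Smooth}
\partial_t\sigma+\rho_0'u_d=0,\qquad \rho_0\partial_tu+\nabla P=\mu\Delta u-g(t)\sigma e,\qquad \dv u=0,
\end{equation}
with the wall conditions \eqref{Wall}.

\subsection{Main results}

We call $\lambda$ a \emph{Floquet exponent} at wave number $k$ if there is a nonzero solution of the form $e^{\lambda t+ik\cdot x}$ times a function of $(t,y)$ that is $2\pi/\omega$-periodic in $t$.

\begin{theorem}\label{ThmNo}
Let $\xi_\pm\in\R$, $V\ge0$ and $\omega>0$ be arbitrary. For all sufficiently large $|k|$:
\begin{enumerate}
\item the system \eqref{Smooth} has an infinite sequence of Floquet exponents $\lambda_j>0$, with $\lambda_j\to0$;
\item if $\kappa=0$, the system $\cL z=0$, $\partial_t\eta=bu$ has a Floquet exponent $\lambda>0$.
\end{enumerate}
\end{theorem}

For the nonlinear results we assume
\begin{equation}\label{Hyp}
0<\kappa<\jump\rho\,gL^2,\qquad \xi_\pm\le0,\qquad \xi_++\xi_-<0 .
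\end{equation}
The upper bound on $\kappa$ says that the inverted state is unstable without vibration. The conditions on $\xi_\pm$ say that the walls exert friction. Some such condition is needed: if $\xi_++\xi_->0$, then $\fa$ is negative on constant horizontal fields, and a shear flow grows whatever $g(t)$ is.

For $k\ne0$ define the added mass and the effective stiffness
\[
M_k=\frac{\rho_+\coth(|k|h_+)+\rho_-\coth(|k|h_-)}{|k|},\qquad
S_k=\kappa|k|^2-\jump\rho\,g+\frac{\jump\rho^2V^2}{2M_k}.
\]
The stiffness $S_k$ increases with $|k|$. So it is positive for all $k\neq0$ exactly when $V>V_c$, where
\begin{equation}\label{Vc}
V_c^2=\frac{2L}{\jump\rho^2}\Big(\rho_+\coth\frac{h_+}L+\rho_-\coth\frac{h_-}L\Big)\Big(\jump\rho\,g-\frac\kappa{L^2}\Big).
\end{equation}

We call initial data $(U_0,\eta_0)$ \emph{compatible} if $\eta_0$ has mean zero, $U_0\in\cV$ satisfies \eqref{Wall}, and $\jump{\mu\DD U_0}\mathbf n$ is parallel to $\mathbf n$ on the initial interface.

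\begin{theorem}\label{ThmStab}
Assume \eqref{Hyp} and let $V>V_c$. There are positive constants $\omega_0,\delta,\gamma,C$, independent of $\omega$, with the following property. If $\omega\ge\omega_0$ and the compatible data $(U_0,\eta_0)$ satisfy
\[
\varepsilon:=\sum_\pm\|U_0\|_{H^8(\Omega_\pm(0))}+(\log\omega)\|\eta_0\|_{H^9(\T)}\le\delta,
\]
then \eqref{NS}--\eqref{Wall} has a global solution with these data, and for all $t\ge0$
\begin{equation}\label{Decay}
\|\eta(t)\|_{C^3}+\|U(t)\|_{L^\infty}+\omega^{-1/2}\|\nabla U(t)\|_{L^\infty}\le C\varepsilon e^{-\gamma t}.
\end{equation}
\end{theorem}

\begin{theorem}\label{ThmInst}
Assume \eqref{Hyp} and let $0\le V<V_c$. There are positive constants $\omega_0,\varepsilon_0,\Lambda,C$, independent of $\omega$, with the following property. For every $\omega\ge\omega_0$, the system \eqref{NS}--\eqref{Wall} has a solution on $(-\infty,0]$ such that
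\[
\|\eta(t)\|_{C^3}+\|U(t)\|_{L^\infty}+\omega^{-1/2}\|\nabla U(t)\|_{L^\infty}\le Ce^{\lambda_\omega t},\qquad \|\eta(0)\|_{L^2}\ge\varepsilon_0 ,
\]
where $\lambda_\omega>0$ and $\lambda_\omega\to\Lambda$ as $\omega\to\infty$.
\end{theorem}

Shifting this solution by multiples of the period gives arbitrarily small perturbations that grow to the fixed size $\varepsilon_0$.

\begin{remark}
The threshold \eqref{Vc} depends neither on the viscosities nor on the slip coefficients, and it stays bounded as $\kappa\to0$. For deep layers and weak tension, $V_c^2\approx2gL/\mathsf A$, where $\mathsf A=\jump\rho/(\rho_++\rho_-)$ is the Atwood number. The container moves by only $V/\omega$. So a vibration of arbitrarily small amplitude stabilizes a container of any given width.
\end{remark}

\begin{remark}
We do not treat $V=V_c$, and Theorem \ref{ThmNo} is a linear statement. The solution in Theorem \ref{ThmStab} comes from a contraction, and we claim uniqueness only in the corresponding ball of the space $\cX$ defined below. The factor $\log\omega$ arises from starting the vibration abruptly on a curved interface. We do not know whether it is necessary. For disturbances produced by an external force that is small in the space $\cY$, the same proof gives bounds with no logarithm.
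\end{remark}

\section{Preliminaries}\label{SecPre}

Except in Section \ref{SecNo}, we assume \eqref{Hyp} and $\omega\ge3$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $V$ and on the physical parameters, but not on $\omega$, $k$ or $\lambda$.

\subsection{The Stokes resolvent}

Let $\cV_k$ be the space of $\varphi\in H^1(I;\mathbb C^d)$ with $ik\cdot\varphi_h+\varphi_d'=0$ and $\varphi_d=0$ on $\partial I$. The forms $\fm$ and $\fa$ induce Hermitian forms on $\cV_k$. For $k\ne0$, choose horizontal axes so that $u_1$ is the component along $k$ and $u_2$ is the one across it (absent if $d=2$). Then
\begin{equation}\label{FormA}
\begin{split}
\fa(u,u)={}&\int_I\mu\Big(4|k|^2|u_1|^2+\big|u_1'+i|k|u_d\big|^2+|k|^2|u_2|^2+|u_2'|^2\Big)\\
&-\sum_\pm\xi_\pm|u_h(\pm h_\pm)|^2 .
\end{split}
\end{equation}
For $\mu=1$ the integral equals $\|u'\|_{L^2}^2+|k|^2\|u\|_{L^2}^2$. Using friction when $k=0$, we get $\fa(u,u)\asymp\|u'\|_{L^2}^2+\br k^2\|u\|_{L^2}^2$ for all $k$. Fix $\nu>0$ with $\fa\ge\nu\br k^2\fm$, and set
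\[
\Pi=\{\Re\lambda\ge-\nu/2\},\qquad \Theta=(1+|\lambda|+|k|^2)^{1/2}.
\]
Taking real and imaginary parts gives
\begin{equation}\label{Coer}
|\lambda\fm(u,u)+\fa(u,u)|\gtrsim\|u'\|_{L^2}^2+\Theta^2\|u\|_{L^2}^2,\qquad\lambda\in\Pi .
\end{equation}
So $R(\lambda)=(\lambda\fm+\fa)^{-1}:\cV_k^*\to\cV_k$ is well defined and holomorphic. Let $[F]$ be the infimum of $\|f^0\|_{L^\infty}+\|f^1\|_{L^\infty}$ over all representations
\begin{equation}\label{Rep}
F(\varphi)=\int_I\Theta^2f^0\cdot\bar\varphi+\Theta f^1\cdot\bar\varphi_h' ,\qquad\varphi\in\cV_k .
\end{equation}

\begin{lemma}\label{LemRes}
For $\lambda\in\Pi$ and every $k$, the field $u=R(\lambda)F$ satisfies
\[
\|u\|_{L^\infty}+\Theta^{-1}\|u'\|_{L^\infty}\lesssim[F].
\]
\end{lemma}

The proof is in Appendix \ref{App}. Let $b^*$ be the functional $\varphi\mapsto\bar\varphi_d(0)$. It vanishes for $k=0$. For $k\neq0$ we write $\varphi_d(0)=-\int_0^{h_+}(\chi(\br ky)\varphi_d)'\,dy$ and use $\varphi_d'=-ik\cdot\varphi_h$. This gives
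\begin{equation}\label{Bstar}
[b^*]\lesssim|k|\Theta^{-2}.
\end{equation}

\subsection{The response of the interface}

For $k\ne0$ and $\lambda\in\Pi$, the number $Y(\lambda)=bR(\lambda)b^*$ is the velocity of the interface under a unit normal load. Set
\[
D(\lambda)=\frac\lambda{Y(\lambda)}+\kappa|k|^2-\jump\rho\,g,\qquad
D^\infty(\lambda)=\frac\lambda{Y(\lambda)}+S_k,\qquad s=|\lambda|+|k| .
\]

\begin{lemma}\label{LemY}
Let $k\ne0$ and $\lambda\in\Pi$.
\begin{enumerate}
\item $|Y|\asymp|k|\Theta^{-2}$. For fixed $k$, $\lambda Y(\lambda)\to1/M_k$ as $|\lambda|\to\infty$.
\item There is $K$ such that $|D|\asymp|D^\infty|\asymp s\Theta^2/|k|$ whenever $s\ge K$.
\item If $S_k>0$, then $D^\infty$ has no zero with $\Re\lambda\ge0$. If $S_k\le0$, it has exactly one. This zero is real and simple, and it is positive when $S_k<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(e_j)$ be an $\fm$-orthonormal basis of eigenvectors of $\fa$, with eigenvalues $\nu_j\ge\nu\br k^2$. Then
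\begin{equation}\label{Yseries}
Y(\lambda)=\sum_j\frac{|be_j|^2}{\lambda+\nu_j},\qquad
\sum_j|be_j|^2=\sup_{\varphi\in\cV_k}\frac{|b\varphi|^2}{\fm(\varphi,\varphi)}=\frac1{M_k}.
\end{equation}
Indeed, $M_k$ is the minimum of $\int_I\rho(|v|^2+|v'|^2/|k|^2)$ over $v\in H^1_0(I)$ with $v(0)=1$.

(1) The numbers $\lambda+\nu_j$ lie in one quadrant and have modulus $\asymp|\lambda|+\nu_j$. Hence
\[
|Y(\lambda)|\asymp Y(|\lambda|)=\sup_\varphi\frac{|b\varphi|^2}{|\lambda|\fm(\varphi,\varphi)+\fa(\varphi,\varphi)} .
\]
The bound $|b\varphi|^2\lesssim|k|\|\varphi\|_{L^2}^2$ gives the upper estimate. The poloidal field with $\varphi_d=\chi(\br ky)$ gives the lower one. The limit follows from \eqref{Yseries} by dominated convergence.

(2) The upper bound follows from (1). If $|\lambda|\ge C_0|k|$ with $C_0$ large, then $|\lambda/Y|\asymp s\Theta^2/|k|$ dominates the remaining terms, which are $O(|k|^2)$. If $|\lambda|\le C_0|k|$, then $|k|$ is large and $s\Theta^2/|k|\asymp|k|^2$. By \eqref{Yseries}, $Y(\lambda)=Y(0)(1+O(|\lambda|/|k|^2))$. Therefore $\lambda/Y=\lambda/Y(0)+O(|k|)$ and $\Re D\ge\kappa|k|^2-C|k|$. Finally, $D^\infty-D=O(|k|)$.

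(3) The zeros solve $\lambda+S_kY(\lambda)=0$. For $\Re\lambda\ge0$ we have $\Re Y>0$, which settles the case $S_k>0$. Since $\Im Y$ and $\Im\lambda$ have opposite signs, the zeros are real when $S_k\le0$. On $[0,\infty)$ the function $\lambda+S_kY(\lambda)$ then has positive derivative, starts at $S_kY(0)$ and tends to $+\infty$.
\end{proof}

\subsection{The function spaces}

Fix $0<\gamma\le\nu/4$. Let $\hat f(\lambda,k,y)$ denote the two-sided Laplace transform in $t$ and the Fourier coefficient in $x$. For $j=0,1,2$ define
\[
\|f\|_j=\sum_k\int_{\Re\lambda=-\gamma}w\,\Theta^{-j}\|\hat f(\lambda,k,\cdot)\|_{L^\infty(I)}\,|d\lambda|,
\qquad w=\br k^2\Big(1+\frac{|\lambda|}\omega\Big)^{1/2}.
\]
We use the same notation for functions of $(t,x)$. Let $\br{\nabla}$ be the multiplier $\br k$.

The space $\cX$ consists of the real pairs $z=(u,\eta)$ supported in $t\ge-2$ such that $\hat u(\lambda,k)\in\cV_k$, $\eta$ has mean zero, \eqref{Kin} holds, and
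\[
\|z\|_\cX=\|u\|_0+\|\partial_yu\|_1+\|\br\nabla\eta\|_0<\infty .
\]
In particular $\|\partial_t\eta\|_0+\|\nabla u\|_1\lesssim\|z\|_\cX$. Since $w\Theta^{-1}\ge\omega^{-1/2}$, elements of $\cX$ are continuous in time, and
\begin{equation}\label{Emb}
\|\eta(t)\|_{C^3}+\|u(t)\|_{L^\infty}+\omega^{-1/2}\|\nabla u(t)\|_{L^\infty}\lesssim e^{-\gamma t}\|z\|_\cX .
\end{equation}

The space $\cY$ consists of the time-dependent functionals on $\cV$ of the form
\[
\br{F,\varphi}=\int_\Omega\big(F_1\cdot\varphi+F_2:\nabla\varphi\big)+\int_\T F_3\,b\varphi .
\]
Its norm is the infimum of $\|F_1\|_2+\|F_2\|_1+\|\br\nabla F_3\|_2$ over such representations. By \eqref{Rep} and \eqref{Bstar},
\begin{equation}\label{Ynorm}
\sum_k\int_{\Re\lambda=-\gamma}w\,[\hat F(\lambda,k)]\,|d\lambda|\lesssim\|F\|_\cY .
\end{equation}

\begin{lemma}\label{LemProd}
Let $f$, $v$ and $\eta$ be supported in $t\ge-2$. Put $p=\nabla\bar\eta$ and $\epsilon=\|\br\nabla\eta\|_0+\|\partial_t\eta\|_0$. Then
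\begin{gather*}
\|fv\|_0\lesssim\|f\|_0\|v\|_0,\qquad \|(\partial_tp)v\|_1\lesssim\epsilon\|v\|_0,\\
\|pv\|_j\lesssim\epsilon\|v\|_j,\qquad \|(\nabla p)v\|_{j+1}\lesssim\epsilon\|v\|_j\qquad(j=0,1).
\end{gather*}
\end{lemma}

\begin{proof}
On $t\ge-2$ the function $e^{-\gamma t}$ agrees with a Schwartz function. When $\lambda$ is shifted by $\gamma+i\tau$, our weights change by at most a power of $2+|\tau|$, uniformly in $\omega$. So each norm taken on the line $\Re\lambda=0$ is bounded by the same norm on $\Re\lambda=-\gamma$.

The transform of a product is a convolution over $(\lambda,k)=(\lambda_1,k_1)+(\lambda_2,k_2)$, with $\Re\lambda_1=0$ and $\Re\lambda_2=-\gamma$. We have $\Theta\ge\br k$ and
\[
\Theta_2\lesssim\Theta+\br{k_1}+|\lambda_1|^{1/2}\lesssim\Theta+\br{k_1}+|\lambda_1|/\br{k_1}.
\]
With $\varkappa=1+\br{k_1}/\br k$, this gives
\begin{equation}\label{Weights}
w\varkappa^2\lesssim w_1w_2,\qquad \frac{\br{k_1}}\Theta\le\varkappa,\qquad
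\frac{\Theta_2}\Theta\lesssim\varkappa\,\frac{\br{k_1}+|\lambda_1|}{\br{k_1}} .
\end{equation}
The transforms of $p$, $\nabla p$ and $\partial_tp$ are bounded in $L^\infty(I)$ by constant multiples of $\br k|\hat\eta|$, $\br k^2|\hat\eta|$ and $\br k|\lambda\hat\eta|$. Each estimate now follows from \eqref{Weights} and Young's inequality. For example, the last one with $j=1$ uses
\[
w\Theta^{-2}\br{k_1}^2=w\,\frac{\br{k_1}}\Theta\,\frac{\Theta_2}\Theta\,\frac{\br{k_1}}{\Theta_2}\lesssim w_1\big(\br{k_1}+|\lambda_1|\big)\,w_2\Theta_2^{-1}. \qedhere
\]
\end{proof}

\section{Linear analysis}\label{SecLin}

We write $\lambda_n=\lambda+in\omega$. In Section \ref{SecHill}, a subscript $n$ on $D$, $\Theta$, $s$ or $w$ means evaluation at $\lambda_n$.

\subsection{Proof of Theorem \ref{ThmNo}}\label{SecNo}

Here constants may depend on $\omega$. At wave number $k$, both systems have the form
\[
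\fm(\partial_tu,\varphi)+\fa(u,\varphi)=g(t)\br{\zeta,B\varphi}_H,\qquad \partial_t\zeta=Bu .
\]
For \eqref{Smooth} we take $H=L^2(I)$, $Bu=\sqrt{\rho_0'}\,u_d$ and $\zeta=-\sigma/\sqrt{\rho_0'}$, with $\rho_0$ in place of $\rho$ in $\fm$. For the interface we take $H=\mathbb C$, $B=\jump\rho^{1/2}b$ and $\zeta=\jump\rho^{1/2}\eta$.

For large $|k|$ the wall terms in \eqref{FormA} are absorbed by the trace inequality, whatever their sign. So \eqref{Coer} holds for $\Re\lambda\ge0$. Also $\|B\varphi\|_H^2\lesssim|k|\|\varphi\|_{L^2}^2$. Hence the compact operator $G(\lambda)=BR(\lambda)B^*$ satisfies
\[
\|G(\lambda)\|\lesssim|k|^{-1},\qquad G(\lambda)^*=G(\bar\lambda).
\]
For real $\lambda\ge0$ it is positive and injective, and $G(\lambda)\le G(0)$.

Let $\lambda\in[0,1]$ and $\zeta=e^{\lambda t}\sum_n\zeta_ne^{in\omega t}$. The system becomes
\begin{equation}\label{Flo}
\lambda_n\zeta_n=G(\lambda_n)(Q\zeta)_n,\qquad (Q\zeta)_n=g\zeta_n+\tfrac{V\omega}2(\zeta_{n-1}+\zeta_{n+1}),
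\end{equation}
with velocity coefficients $R(\lambda_n)B^*(Q\zeta)_n$. On $\ell^2(\{n\ge1\};H)$, let $Q_+$ be the truncation of $Q$, which is self-adjoint. Let $\mathsf P=\operatorname{diag}(G(\lambda_n)/\lambda_n)$, and let $\iota$ embed $H$ as the first component. For large $|k|$ we have $\|\mathsf P\|\|Q_+\|\le1/2$. The equations with $n\ge1$ then determine $(\zeta_n)_{n\ge1}$ from $\zeta_0$, and
\[
\zeta_1=T\zeta_0,\qquad T=\tfrac{V\omega}2\,\iota^*\sum_{j\ge0}\mathsf P(Q_+\mathsf P)^j\,\iota,\qquad \|T\|\lesssim|k|^{-1}.
\]
For $n\le-1$ the operator $\mathsf P$ is replaced by $\mathsf P^*$, so $\zeta_{-1}=T^*\zeta_0$. The remaining equation is
\[
\lambda\zeta_0=G(\lambda)E(\lambda)\zeta_0,\qquad E=g+\tfrac{V\omega}2(T+T^*).
\]
For large $|k|$, the operator $E$ is self-adjoint and $g/2\le E\le2g$. Let $\theta_j(\lambda)$ be the $j$-th eigenvalue of $E^{1/2}GE^{1/2}$ in decreasing order. It is continuous in $\lambda$, positive, and less than $1$. So $\theta_j(\lambda)=\lambda$ has a root in $(0,1)$, and this root is a Floquet exponent. The coefficients $\zeta_n$ decay faster than any power of $n$, as one sees by iterating \eqref{Flo}.

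For the interface there is one index $j$. For \eqref{Smooth} there are infinitely many. The roots tend to zero because $\theta_j$ is at most $2g$ times the $j$-th eigenvalue of $G(0)$. \qed

\subsection{The Hill system}\label{SecHill}

We return to \eqref{Hyp} and put $q=\jump\rho V\omega/2$. The next lemma excludes parametric resonance and identifies the restoring force.

\begin{lemma}\label{LemHill}
Let $\alpha\ge-\nu/2$, and suppose that for every $k\ne0$ the function $D^\infty$ has no zero in $\{\Re\lambda\ge\alpha\}$. Then for all large $\omega$, all $k\ne0$ and all $\lambda$ with $\Re\lambda\ge\alpha$, the system
\begin{equation}\label{Hill}
D_n\eta_n-q(\eta_{n-1}+\eta_{n+1})=h_n,\qquad n\in\Z,
\end{equation}
is uniquely solvable, with
\begin{equation}\label{HillEst}
\sum_nw_ns_n|\eta_n|\lesssim\sum_nw_n|k|\Theta_n^{-2}|h_n|=:\mathsf H .
\end{equation}
\end{lemma}

\begin{proof}
After relabeling we may assume $|\Im\lambda|\le\omega/2$. For $n\ne0$ we have $|\lambda_n|\ge\omega/2$, and Lemma \ref{LemY}(2) gives
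\[
|D_n|\asymp\frac{s_n\Theta_n^2}{|k|}\gtrsim\frac{\omega(\omega+|k|^2)}{|k|}\gtrsim\omega^{3/2}.
\]
So $q/|D_n|\lesssim\omega^{-1/2}$. Moreover $w_n\asymp w_{n+1}$ for all $n$, and $s_n\asymp s_{n+1}$ when both indices are nonzero.

Divide the equations with $n\ne0$ by $D_n$ and regard $\eta_0$ as given. The coupling between the remaining unknowns has norm $O(\omega^{-1/2})$ in $\ell^1(w_ns_n)$. A Neumann series therefore gives $\eta_n=t_n\eta_0+\tilde\eta_n$, where
\begin{gather}
t_{\pm1}=\frac q{D_{\pm1}}\big(1+O(\omega^{-1/2})\big),\qquad
\sum_{n\ne0}w_ns_n|t_n|\lesssim w_0\sum_\pm\frac{\omega|k|}{\Theta_{\pm1}^2}\lesssim w_0|k|,\label{Tail}\\
\sum_{n\ne0}w_ns_n|\tilde\eta_n|\lesssim\mathsf H .\label{Tail2}
\end{gather}
The equation with $n=0$ becomes
\[
D^\omega\eta_0=h_0+q(\tilde\eta_1+\tilde\eta_{-1}),\qquad D^\omega:=D_0-q(t_1+t_{-1}).
\]
We claim that $|D^\omega|\gtrsim s_0\Theta_0^2/|k|$.

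Since $s_{\pm1}\gtrsim\omega$ and $\Theta_{\pm1}^2\gtrsim\omega$, we have $|qt_{\pm1}|\lesssim|k|$. On the other hand $s_0\Theta_0^2/|k|\ge s_0|k|$. So the claim follows from Lemma \ref{LemY}(2) when $s_0$ exceeds a fixed constant.

There remain finitely many $k$ and a compact set of $\lambda$. On it, Lemma \ref{LemY}(1) gives $D_{\pm1}/\omega^2\to-M_k$ uniformly as $\omega\to\infty$. Hence
\begin{equation}\label{Limit}
D^\omega\longrightarrow D+\frac{\jump\rho^2V^2}{2M_k}=D^\infty
\end{equation}
uniformly. Since $D^\infty$ does not vanish there, the claim follows.

By \eqref{Tail2} and $q\lesssim s_{\pm1}$, we have $w_0q|\tilde\eta_{\pm1}|\lesssim\mathsf H$. Thus
\[
w_0s_0|\eta_0|\lesssim|k|\Theta_0^{-2}\big(w_0|h_0|+\mathsf H\big)\lesssim\mathsf H .
\]
Together with \eqref{Tail}, \eqref{Tail2} and $|k|\le s_0$, this proves \eqref{HillEst}.
\end{proof}

\subsection{The linearized problem}

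Let $V>V_c$. By Lemma \ref{LemY}(2), the zeros of the functions $D^\infty$ in $\Pi$ involve finitely many $k$ and a bounded set of $\lambda$. By Lemma \ref{LemY}(3), they have negative real part. We fix $\gamma\in(0,\nu/4]$ so that Lemma \ref{LemHill} applies with $\alpha=-2\gamma$.

\begin{proposition}\label{PropLin}
For all large $\omega$ there is a linear map $\cL^{-1}$ with the following property. If $F\in\cY$ is supported in $t\ge0$, then $z=\cL^{-1}F\in\cX$ is supported in $t\ge0$, solves $\cL z=F$, and satisfies $\|z\|_\cX\lesssim\|F\|_\cY$.
\end{proposition}

\begin{proof}
For $k=0$ we take $\hat\eta=0$ and $\hat u=R\hat F$, and apply Lemma \ref{LemRes}. For $k\ne0$, the transformed equations are
\[
\hat u=R\hat F+r\,Rb^*,\qquad \lambda\hat\eta=bR\hat F+Yr,
\]
where the load on the interface is
\[
r=\big(\jump\rho\,g-\kappa|k|^2\big)\hat\eta(\lambda)+q\big(\hat\eta(\lambda+i\omega)+\hat\eta(\lambda-i\omega)\big).
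\]
Eliminating $r$, we find that $\eta_n=\hat\eta(\lambda_n)$ solves \eqref{Hill} with $h_n=h(\lambda_n)$ and $h=bR\hat F/Y$. Lemmas \ref{LemRes} and \ref{LemY} give $|k|\Theta^{-2}|h|\lesssim[\hat F]$. By Lemma \ref{LemHill},
\begin{equation}\label{EtaEst}
\sum_nw_ns_n|\hat\eta(\lambda_n)|\lesssim\sum_nw_n[\hat F(\lambda_n)].
\end{equation}
To estimate the velocity we use the second expression for the load, $r=(\lambda\hat\eta-bR\hat F)/Y$, which does not contain $q$. By Lemma \ref{LemRes} and \eqref{Bstar},
\begin{equation}\label{UEst}
\|\hat u\|_{L^\infty}+\Theta^{-1}\|\hat u'\|_{L^\infty}\lesssim[\hat F]+|\lambda\hat\eta| .
\end{equation}
We integrate \eqref{EtaEst} over $\Re\lambda=-\gamma$, $|\Im\lambda|\le\omega/2$, and sum over $k$. With \eqref{UEst} and \eqref{Ynorm}, this gives the bound.

It remains to check the support. The matrix of \eqref{Hill} is holomorphic in $\lambda$, hence so is its inverse. For each $k$ the solution therefore has the form $\hat z(\lambda)=\sum_nK_n(\lambda)\hat F(\lambda_n)$. The series converges in the norm just estimated, and each $K_n$ is holomorphic and polynomially bounded in $\Re\lambda>-2\gamma$. By the Paley--Wiener--Schwartz theorem, every term is the transform of a distribution supported in $t\ge0$.
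\end{proof}

\section{Nonlinear stability and instability}\label{SecNon}

\subsection{The nonlinear terms}

\begin{lemma}\label{LemNon}
There is $\delta_1>0$, independent of $\omega$, such that
\[
\|\cN(z)-\cN(z')\|_\cY\lesssim\big(\|z\|_\cX+\|z'\|_\cX\big)\|z-z'\|_\cX
\]
whenever $\|z\|_\cX,\|z'\|_\cX\le\delta_1$.
\end{lemma}

\begin{proof}
Let $\mathfrak c$ stand for any tensor that is analytic in $p$ near $p=0$, with Taylor coefficients constant on each side of $y=0$. Let $v$ stand for $u$ or $\partial_t\bar\eta$. Expanding \eqref{Weak}, we see that $\cN(z)$ has a representation in which $F_1$ and $F_2$ are sums of terms of the following types:
\begin{align*}
F_1:&\quad \partial_t(\mathfrak c\,p\,u),\quad (\partial_tp)\,\mathfrak c\,u,\quad (\nabla p)\,\mathfrak c\,uv,\quad (\nabla p)\,\mathfrak c\,\nabla u,\quad (\nabla p)(\nabla p)\,\mathfrak c\,u;\\
F_2:&\quad \mathfrak c\,uv,\quad \mathfrak c\,p\,\nabla u,\quad (\nabla p)\,\mathfrak c\,u .
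\end{align*}
Also $F_3=\kappa\dv\big(((1+|\nabla\eta|^2)^{-1/2}-1)\nabla\eta\big)$.

We have $\|v\|_0+\|\nabla u\|_1\lesssim\|z\|_\cX$. Moreover
\[
\|f\|_2\le\|f\|_1\le\|f\|_0,\qquad \|\partial_tf\|_2\le\|f\|_0,
\]
and $\|\br\nabla\dv f\|_2\lesssim\|f\|_0$ for horizontal derivatives. Expand $\mathfrak c$ and $F_3$ in power series and apply Lemma \ref{LemProd} to one factor at a time. This writes $\cN=\sum_{j\ge2}\cN_j$, where $\cN_j:\cX^j\to\cY$ is $j$-linear with norm at most $C^j$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmStab}}

Let $u_0$ be the flattened initial velocity. It belongs to $\cV$, and its $H^8$ norm on each side of $y=0$ is $O(\varepsilon)$.

\emph{Step 1: extension of the data.} For $f$ with mean zero, define $\mathcal Ef\in\cV$ by
\[
\widehat{\mathcal Ef}(k)=\hat f(k)\big(ik|k|^{-2}\chi'(y),\ \chi(y)\big),
\]
so that $b\mathcal Ef=f$. Take $\theta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
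\[
\eta^*=\theta(t)(\eta_0+t\,bu_0),\qquad u^*=\theta(t)u_0+\theta'(t)\,\mathcal E(\eta_0+t\,bu_0).
\]
Then $z^*=(u^*,\eta^*)$ satisfies \eqref{Kin}, takes the initial values at $t=0$, and $\|z^*\|_\cX\lesssim\varepsilon$.

\emph{Step 2: the residual.} Let $\cR=\cL z^*-\cN(z^*)$. We claim that
\begin{equation}\label{Resid}
\|\mathbf 1_{t>0}\cR\|_\cY\lesssim\varepsilon .
\end{equation}
Write $\cR=\cR_0-2q\cos(\omega t)\,b^*\eta^*$. The functional $\cR_0$ does not depend on $\omega$, and it is smooth and compactly supported in $t$. In each estimate below, the sum over $k$ converges and is $O(\varepsilon)$ by the regularity of the data. So we display only the integrals in $\tau=\Im\lambda$. We use $\Theta^2\ge1+|\tau|$.

At $t=0$, integrate by parts in the convective and viscous terms of \eqref{Weak}. The convective term leaves no boundary contribution, by \eqref{Kin}. By compatibility, the viscous term leaves only a normal load on the interface. So $\cR_0(0)$ has a representation with $F_2=0$. The transform of $\mathbf 1_{t>0}\theta$ is $O(\br\tau^{-1})$. Thus $\mathbf 1_{t>0}\theta\,\cR_0(0)$ contributes
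\[
\int\br\tau^{1/2}\br\tau^{-1}\br\tau^{-1}\,d\tau<\infty .
\]
The difference $\cR_0-\theta\cR_0(0)$ vanishes at $t=0$. After the cutoff its transform is $O(\br\tau^{-2})$, and it contributes
\[
\int\br\tau^{1/2}\br\tau^{-1/2}\br\tau^{-2}\,d\tau<\infty .
\]
The oscillating term is of type $F_3$. Its two parts, coming from $\theta\eta_0$ and $t\theta\,bu_0$, contribute the integrals
\[
\sum_\pm\int\Big(1+\frac{|\tau|}\omega\Big)^{1/2}\frac{\omega\,d\tau}{\br\tau\br{\tau\pm\omega}^{j}}
\]
with $j=1$ and $j=2$ respectively. The first is $O(\log\omega)$ and the second is $O(1)$. Since $\varepsilon$ contains $(\log\omega)\|\eta_0\|_{H^9}$, this proves \eqref{Resid}.

\emph{Step 3: the fixed point.} On the closed subspace of $\cX$ formed by the pairs supported in $t\ge0$, consider the map
\[
\tilde z\longmapsto\cL^{-1}\Big(\cN(z^*+\tilde z)-\cN(z^*)-\mathbf 1_{t>0}\cR\Big).
\]
Since $\cN$ is local in time, the argument of $\cL^{-1}$ is supported in $t\ge0$. By Proposition \ref{PropLin}, Lemma \ref{LemNon} and \eqref{Resid}, the map is a contraction on a ball whose radius is independent of $\omega$, provided $\delta$ is small. Its fixed point satisfies $\|\tilde z\|_\cX\lesssim\varepsilon$.

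Then $z=z^*+\tilde z$ solves $\cL z=\cN(z)$ for $t>0$. It takes the initial values, because $\tilde z$ is continuous and vanishes for $t\le0$. Finally, \eqref{Emb} and $U\circ\Phi=Nu$ give \eqref{Decay}. \qed

\subsection{Proof of Theorem \ref{ThmInst}}

Since $V<V_c$, we have $S_k<0$ for a finite, nonempty set of $k\neq0$. Let $\Lambda>0$ be the largest of the zeros given by Lemma \ref{LemY}(3), attained at $k=k_*$.

\emph{Step 1: a growing mode.} The construction of $t_n$ and $D^\omega$ in the proof of Lemma \ref{LemHill}, and the convergence \eqref{Limit}, did not use the hypothesis on zeros. The function $D^\omega$ is holomorphic near $\Lambda$ and real on the real axis. By Hurwitz's theorem, for large $\omega$ it has exactly one zero $\lambda_\omega$ near the simple zero $\Lambda$. This zero is real, and $\lambda_\omega\to\Lambda$. With $\lambda=\lambda_\omega$ and $k=k_*$, put
\[
\eta_0=1,\qquad \eta_n=t_n\quad(n\ne0),\qquad u_n=\frac{\lambda_n\eta_n}{Y(\lambda_n)}R(\lambda_n)b^* .
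\]
Then $z^{(1)}=\Re\sum_n(u_n,\eta_n)e^{\lambda_nt+ik_*\cdot x}$ solves $\cL z^{(1)}=0$ and \eqref{Kin}. By \eqref{Tail},
\[
\eta^{(1)}(0,x)=\cos(k_*\cdot x)+O(\omega^{-1}).
\]

\emph{Step 2: the nonlinear solution.} Consider series
\[
f=\sum_{j\ge1}\ \sum_{n,k}f_{j,n,k}(y)\,e^{(j\lambda_\omega+in\omega)t+ik\cdot x}.
\]
Define the norms $\|\cdot\|_0,\|\cdot\|_1,\|\cdot\|_2$ and the spaces $\cX,\cY$ as before, with the integral in $\lambda$ replaced by the sum over $\lambda=j\lambda_\omega+in\omega$ and with no support condition. These frequencies are closed under addition, and \eqref{Weights} holds for all complex $\lambda_1,\lambda_2$. So Lemmas \ref{LemProd} and \ref{LemNon} hold in these spaces, and $\cN(z)$ contains only terms with $j\ge2$.

For such terms $j\lambda_\omega\ge3\Lambda/2$ when $\omega$ is large. Lemma \ref{LemHill} applies with $\alpha=3\Lambda/2$. Hence \eqref{EtaEst} and \eqref{UEst} give a uniformly bounded inverse of $\cL$ on series with $j\ge2$. Also $\|z^{(1)}\|_\cX\lesssim1$, by \eqref{Tail} and \eqref{UEst}.

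For a small $\epsilon>0$ independent of $\omega$, the contraction principle now solves
\[
\tilde z=\cL^{-1}\cN(\epsilon z^{(1)}+\tilde z),\qquad \|\tilde z\|_\cX\lesssim\epsilon^2 .
\]
The series $z=\epsilon z^{(1)}+\tilde z$ converges for $t\le0$ and is a solution there. The bound in the theorem follows as in \eqref{Emb}. Since $\eta(0,x)=\epsilon\cos(k_*\cdot x)+O(\epsilon\omega^{-1}+\epsilon^2)$, we get $\|\eta(0)\|_{L^2}\gtrsim\epsilon$. \qed

\appendix
\section{Proof of Lemma \ref{LemRes}}\label{App}

We may assume that $F$ is given by \eqref{Rep} with $|f^0|,|f^1|\le1$.

\emph{Step 1: a scalar problem.} Let $c\in\{1,4\}$. Suppose that $v\in H^1(I)$ satisfies, for all $\phi\in H^1(I)$,
\begin{equation}\label{Scalar}
\int_I(\lambda\rho+c\mu|k|^2)v\bar\phi+\mu v'\bar\phi'-\sum_\pm\xi_\pm(v\bar\phi)(\pm h_\pm)=\int_I\Theta^2f\bar\phi+\Theta\tilde f\bar\phi',
\end{equation}
where $f$ and $\tilde f$ are $O(1)$. We claim that $|v|+\Theta^{-1}|v'|\lesssim1$.

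After decreasing $\nu$ if necessary, the form on the left satisfies \eqref{Coer}. Fix $y_0\in I$ and let $\varpi=e^{-a\Theta|y-y_0|}$, with $a>0$ small. The value of the form at $(v,\varpi^2v)$ differs from its value at $(\varpi v,\varpi v)$ by $O(a)$ times the right side of \eqref{Coer} for $\varpi v$. Hence
\[
\Theta^2\|\varpi v\|_{L^2}^2+\|(\varpi v)'\|_{L^2}^2\lesssim\Theta^2\|\varpi\|_{L^2}^2\lesssim\Theta .
\]
This gives $|v(y_0)|\lesssim1$. It also shows that $|v'|$ has mean $O(\Theta)$ on intervals of length $\asymp1/\Theta$. By \eqref{Scalar}, the function $\mu v'-\Theta\tilde f$ has derivative $O(\Theta^2)$. So it is $O(\Theta)$ everywhere, and the claim follows.

This settles the case $k=0$, where $u_d=0$. For $k\ne0$ it settles the component $u_2$, which decouples.

\emph{Step 2: local averages.} Let $k\ne0$ and $v=u_d$, so that $u_1=iv'/|k|$. In terms of $v\in H^2\cap H^1_0$, the form $\lambda\fm+\fa$ is bounded and coercive for the norm
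\[
\|v\|_*^2=\Theta^2\|v\|_{L^2}^2+\Theta^2|k|^{-2}\|v'\|_{L^2}^2+|k|^{-2}\|v''\|_{L^2}^2 .
\]
Now take $\varpi=e^{-a\br{|k|(y-y_0)}}$. It satisfies $|\varpi^{(j)}|\lesssim a|k|^j\varpi$ for $j=1,2$. Test with the poloidal field whose vertical component is $\varpi^2v$. The commutators are $O(a)\|\varpi v\|_*^2$, and the right side is at most $C\Theta\|\varpi\|_{L^2}\|\varpi v\|_*$. So $\|\varpi v\|_*^2\lesssim\Theta^2/|k|$.

Consequently $|v|^2+|u_1|^2+\Theta^{-2}|u_1'|^2$ has mean $O(1)$ on every interval of length $\asymp1/|k|$. Since $v'=-i|k|u_1$, it follows that $\|v\|_{L^\infty}\lesssim1$.

\emph{Step 3: the normal stress.} Extend $\fa$ by formula \eqref{FormA} to all $\varphi\in H^1$ with $\varphi_d\in H^1_0$. The map $\varphi\mapsto i|k|\varphi_1+\varphi_d'$ sends this space onto $L^2(I)$ and has kernel $\cV_k$. So there is $\Sigma\in L^2(I)$ such that
\[
\lambda\fm(u,\varphi)+\fa(u,\varphi)+\int_I\Sigma\,\overline{(i|k|\varphi_1+\varphi_d')}=F(\varphi)
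\]
for all such $\varphi$. Vertical test fields give
\[
\Sigma'=\lambda\rho v-i|k|\mu(u_1'+i|k|v)-\Theta^2f^0_d .
\]
By Step 2, $\Sigma$ oscillates by $O(\Theta^2/|k|)$ on intervals of length $\asymp1/|k|$. Taking for $\varphi_1$ a bump function on such an interval shows that the corresponding weighted mean of $\Sigma$ is $O(\Theta^2/|k|)$. Hence $|k|\|\Sigma\|_{L^\infty}\lesssim\Theta^2$.

\emph{Step 4: conclusion.} Horizontal test fields show that $u_1$ solves \eqref{Scalar} with $c=4$ and
\[
f=f^0_1+i|k|\Theta^{-2}\Sigma,\qquad \tilde f=f^1_1-i|k|\Theta^{-1}\mu v .
\]
Both are $O(1)$, by Steps 2 and 3. Step 1 gives $|u_1|+\Theta^{-1}|u_1'|\lesssim1$. Finally, $|v'|=|k||u_1|\lesssim\Theta$. \qed

\end{document}
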